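\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newenvironment{proof}{\noindent \emph{Proof. }}{\hfill $\square$\medskip}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}

\title{The Kepler Problem for Spheres of $k$ Sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a packing of $\mathbb{R}^3$ by spheres of at most $k$ sizes has density at most $1-(1-\pi/\sqrt{18})^k$, whatever the sizes.
This bound is optimal for every $k$.
It follows from a relative form of the Kepler conjecture: equal spheres never fill more than $\pi/\sqrt{18}$ of the space left by larger ones.
We also find the optimal bound when the share of each size is prescribed, and the exact order of the gap to the bound as a function of the size ratios.
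The proof combines three inequalities of Hales on equal spheres with a new geometric estimate that can be checked by hand.
\end{abstract}

\section{Introduction}

In this paper, spheres are solid balls of $\mathbb{R}^3$, and they form a {\bf packing} if no two of them overlap.
The {\bf density} of a packing is the upper limit, as $t\to\infty$, of the fraction of $[-t,t]^3$ that it covers.
Given radii $r_1>\dots>r_k$, we write $\delta(r_1,\dots,r_k)$ for the supremum of the densities of the packings which use only these radii.
It is enough to consider {\bf periodic} packings, that is, packings invariant under a lattice of translations: one can keep the spheres lying in a large cube and repeat this cube.

For one size, the Kepler conjecture, proved by Hales with Ferguson \cite{Hal05,Hal12,Hal17}, gives the value
\[
\Delta:=\frac{\pi}{\sqrt{18}}=0.74048\ldots
\]
Much less is known for several sizes, although such mixtures are standard models of alloys, colloids and granular materials.
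Dense binary packings have been searched for numerically \cite{HST12}.
Upper bounds have been computed one size ratio at a time, by semidefinite programming \cite{LOV14} or, for the ratio $\sqrt2-1$, by a decomposition into tetrahedra: Fernique and Pchelina \cite{FP25} obtain $0.8126$, while the conjectured value is about $0.793$.
None of these bounds is known to be sharp.
In the plane, by contrast, there is a bound valid for all ratios \cite{Flo60}, and several exact values are known \cite{BF22}.

We consider here the question that remains when the radii are left free: how much of the space can be filled with $k$ sizes of spheres?
There is a natural strategy, which goes back at least to the work of Furnas on aggregates \cite{Fur31}.
Pack the large spheres optimally, fill the holes with much smaller spheres, and repeat.
Each step fills nearly a proportion $\Delta$ of what is left, so that the density approaches $1-(1-\Delta)^k$.

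This value is stated to be an upper bound in the physics literature \cite{Tor02,TS10,Tor18}.
However, the only justification we could find there is the above construction, which says nothing against a denser arrangement of spheres of comparable sizes.
The closest rigorous result is due to de Laat \cite{Laa16}.
He proved that $\delta(1,r)$ {\em tends} to $1-(1-\Delta)^2$ as $r\to0$, and obtained the corresponding iterated limit for $k$ sizes.
His theorem holds for arbitrary shapes, whereas the upper bound does not: Koch snowflakes of two suitable sizes tile the plane, but congruent ones do not.
A proof must therefore use the geometry of spheres.
Our main result is the following.

\begin{theorem}
\label{th:main}
In a periodic sphere packing of $\mathbb{R}^3$, let $\varphi$ be the density of the spheres of some given radius, and let $\Phi$ be the total density of the spheres of larger radii.
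Then
\[
\varphi\leq\Delta\,(1-\Phi).
\]
\end{theorem}

There is no assumption on the larger radii.
The case $\Phi=0$ is the Kepler conjecture.

\begin{corollary}
\label{cor:k}
Every packing of spheres of at most $k$ sizes has density at most
\[
1-\left(1-\frac{\pi}{\sqrt{18}}\right)^k,
\]
and no smaller constant has this property.
\end{corollary}

The optimal constant is thus $0.93264\ldots$ for binary packings and $0.98252\ldots$ for ternary ones.
We can also say exactly how the volume can be shared among the sizes.
Let $\varphi_i$ denote the density of the spheres of radius $r_i$.

\begin{corollary}
\label{cor:region}
The closure of the set of vectors $(\varphi_1,\dots,\varphi_k)$, over all radii $r_1>\dots>r_k$ and all periodic packings with these radii, is the polytope
\[
0\leq\varphi_i\leq\Delta\,(1-\varphi_1-\dots-\varphi_{i-1}),\qquad 1\leq i\leq k.
\]
\end{corollary}

For example, if the small spheres account for a fraction $x$ of the covered volume of a binary packing, then its density is at most
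\[
\min\left(\frac{\Delta}{1-x},\ \frac{\Delta}{x+\Delta(1-x)}\right).
\]
The Furnas model of granular mixtures, with the close packing density as input, is therefore a rigorous upper bound at every size ratio.

Finally, the larger spheres always cost some extra volume, in proportion to their surface.
This shows that, for $k\geq2$, no packing reaches the bound of Corollary~\ref{cor:k}, and it gives the exact order of convergence in de Laat's theorem for spheres in $\mathbb{R}^3$.

\begin{theorem}
\label{th:rate}
There is an absolute constant $c>0$ such that, for all radii $r_1>\dots>r_k$,
\[
c\,(1-\Delta)^k\sum_{i=1}^{k-1}\frac{r_{i+1}}{r_i}
\ \leq\ 1-(1-\Delta)^k-\delta(r_1,\dots,r_k)
\ \leq\ 7\sum_{i=1}^{k-1}\frac{r_{i+1}}{r_i}.
\]
\end{theorem}

Let us explain why Theorem~\ref{th:main} does not simply follow from the Kepler conjecture.
One would like to replace each large sphere by small ones, with density $\Delta$, but there is not enough room.
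For instance, a sphere of radius $1.99$ contains only one unit sphere, whereas almost six would be needed.

A better attempt is local.
Given a small sphere, replace each larger sphere by the nearest small sphere that it contains.
The resulting Voronoi cell of the given sphere avoids the larger spheres, and these cells do not overlap.
In the plane, Fejes T\'oth's bound on Voronoi cells then yields the analogue of Theorem~\ref{th:main}, a case that we regard as classical (see \cite[Chapter~III]{FT53}).
In space, the smallest cell is a regular dodecahedron \cite{HM10}, so that this argument gives $0.7547$ instead of $\Delta$.
This is the very obstacle that makes the Kepler conjecture hard.

We therefore go inside the second proof of that conjecture \cite{Hal12}, which is based on cells introduced by Marchal \cite{Mar11}.
That proof credits each unit sphere with volume located up to distance $\sqrt2$ from its center, and a larger sphere may take away part of this volume.
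But a larger sphere also keeps other unit spheres at a distance, and this creates slack in Hales' inequalities.
We show that the slack always exceeds the loss.
The margin is narrow: for a tangent sphere, the net loss is less than $0.199$ and the slack is $0.2033\ldots$

The inequalities that we quote from \cite{Hal12} rely on computer calculations, which have been formally verified \cite{Hal17}.
We need no further one.
Note that we do not determine $\delta(1,r)$ for a given $r$.
In particular, for $r=\sqrt2-1$, our bound is weaker than that of \cite{FP25}.

Section~\ref{sec:cells} presents Marchal cells and the inequalities we borrow.
Section~\ref{sec:strategy} reduces Theorem~\ref{th:main} to an estimate around a single sphere.
This estimate is proved for a tangent larger sphere in Section~\ref{sec:tangent}, and in general in Section~\ref{sec:away}.
Section~\ref{sec:several} deduces the corollaries and Theorem~\ref{th:rate}.
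Two technical points about cells are postponed to the appendices.

\section{Marchal cells}
\label{sec:cells}

\subsection{Definitions and properties}

Let $B(x,\rho)$ be the closed ball with center $x$ and radius $\rho$.
We identify a packing of unit spheres with the set $V$ of its centers.
It is {\bf saturated} if no unit sphere can be added.
We cannot assume this here, because the larger spheres leave big holes in $V$.

\begin{definition}
For $v\in V$, let $P_v$ be the (closed) Voronoi cell of $v$ in $V$.
The {\bf truncated cell} of $v$ is $S_v:=P_v\cap B(v,\sqrt2)$.
A unit vector $u$ is a {\bf free direction} at $v$ if $v+\sqrt2u\in P_v$.
We denote by $\theta_v$ the total solid angle of the free directions at $v$.
\end{definition}

Call {\bf short} a set $\sigma$ of two, three or four points of $V$ whose circumradius is less than $\sqrt2$.
An {\bf apex} of a set $\sigma\subset V$ is a point at distance exactly $\sqrt2$ from each point of $\sigma$ and at least $\sqrt2$ from each point of $V$.

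\begin{definition}
The {\bf Marchal cells} of $V$ are the following sets:
\begin{itemize}
\item for $v\in V$, the union of the segments joining $v$ to the apexes of $\{v\}$ ($1$-cell);
\item for a short pair $\sigma$, the union of the triangles $\conv(\sigma\cup\{\xi\})$ over the apexes $\xi$ of $\sigma$ ($2$-cell);
\item for a short triple $\sigma$ and an apex $\xi$ of $\sigma$, the tetrahedron $\conv(\sigma\cup\{\xi\})$ ($3$-cell);
\item for a short quadruple $\sigma$, the tetrahedron $\conv(\sigma)$ ($4$-cell).
\end{itemize}
The {\bf vertices} of a cell are the points of $V$ which define it, and its {\bf edges} are the pairs of vertices.
\end{definition}

For a saturated packing, these are the cells of \cite[Definition~6.51]{Hal12}, up to null sets.
Hales further cuts the $1$-cells and $2$-cells into finitely many pieces, which is immaterial because the quantities below are additive.
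We do not need his $0$-cells, which lie outside the truncated cells.
The next property is essentially in \cite{Ede95,Hal12}.
Appendix~\ref{sec:partition} gives a proof that does not use saturation.

\begin{proposition}
\label{prop:partition}
Up to null sets, the Marchal cells partition $\bigcup_v S_v$.
Their solid angles at a point of $V$ add up to $4\pi$, and their dihedral angles along a short pair add up to $2\pi$.
\end{proposition}

\subsection{Hales' inequalities}

With $\omega:=3\arccos\frac13-\pi$, set
\[
m_1:=\frac{\sqrt2\,\omega}{2(\pi-5\omega)}=1.012080\ldots,
\qquad
m_2:=\frac{\sqrt2\,(6\omega-\pi)}{24(\pi-5\omega)}=0.0254145\ldots,
\]
so that $8m_1-96m_2=4\sqrt2$.
For a length $\ell\geq2$, set
\[
L(\ell):=\max\left(0,\ 1-\frac{\ell-2}{0.52}\right).
\]
For a cell $X$, let $\operatorname{sol}(X)$ be the sum of the solid angles at its vertices, let $\operatorname{dih}(X,\eta)$ be its dihedral angle along an edge $\eta$ of length $|\eta|$, and set
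\[
\gamma(X):=\vol(X)-\frac{2m_1}{\pi}\operatorname{sol}(X)+\frac{8m_2}{\pi}\sum_{\eta\text{ edge of }X}\operatorname{dih}(X,\eta)\,L(|\eta|).
\]
An edge is {\bf critical} if its half-length lies in a fixed interval $[h_-,h_+]$, with $h_-\approx1.23175$ and $h_+=1.3254$.
Let $n(X)$ be the number of critical edges of $X$.
To each critical edge $\eta$ of $X$, Hales attaches a correction $\beta(\eta,X)$ \cite[Definition~6.90]{Hal12}.
We only need to know that it is determined by the edge lengths of $X$, that it vanishes unless $X$ is a $4$-cell, and that its sum over the critical edges of $X$ is zero.

\begin{proposition}[Hales {\cite[6.92, 6.93 and 6.95]{Hal12}}]
\label{prop:hales}
In a saturated packing $V$ of unit spheres:
\begin{enumerate}
\item every cell $X$ without a critical edge satisfies $\gamma(X)\geq0$;
\item every critical edge $\eta$ satisfies
\[
\sum_{X\text{ with edge }\eta}\left(\frac{\gamma(X)}{n(X)}+\beta(\eta,X)\right)\geq0;
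\]
\item every $v\in V$ satisfies $\sum_{w\in V\setminus\{v\}}L(|v-w|)\leq12$.
\end{enumerate}
\end{proposition}

The third inequality holds in every packing, since adding spheres can only increase its left-hand side.
So do the first two, for $2$-, $3$- and $4$-cells, thanks to the following lemma, proved in Appendix~\ref{sec:saturation}.

\begin{lemma}
\label{lem:saturation}
Let $\eta$ be a short pair of a packing of unit spheres.
There is a saturated packing containing $\eta$ in which the cells with edge $\eta$ are the same.
\end{lemma}

\subsection{Keeping track of the slack}

Define the {\bf slack} of $v\in V$ by $s_v:=12-\sum_{w\neq v}L(|v-w|)$, and set
\[
a:=\frac{2\sqrt2}{3}-\frac{2m_1}{\pi}=0.29849\ldots,
\qquad
b:=8m_2=0.203316\ldots
\]
For periodic objects, sums and volumes are always taken modulo the lattice of periods.

\begin{proposition}
\label{prop:global}
Every periodic packing $V$ of unit spheres satisfies
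\[
\sum_v\vol(S_v)\ \geq\ \sum_v\left(4\sqrt2+a\,\theta_v+b\,s_v\right).
\]
\end{proposition}

\begin{proof}
Add the first inequality of Proposition~\ref{prop:hales} over the $2$-, $3$- and $4$-cells without a critical edge, and the second one over the critical edges.
The corrections cancel, and we get $\sum\gamma(X)\geq0$, where the sum is over all the $2$-, $3$- and $4$-cells.
The $1$-cell of $v$ has solid angle $\theta_v$ and volume $\frac{2\sqrt2}{3}\theta_v$.
By Proposition~\ref{prop:partition}, and since each edge has two endpoints,
\[
\sum\gamma(X)=\sum_v\left(\vol(S_v)-\frac{2\sqrt2}{3}\theta_v-\frac{2m_1}{\pi}(4\pi-\theta_v)+8m_2(12-s_v)\right).
\]
We conclude with $8m_1-96m_2=4\sqrt2$.
\end{proof}

\section{Proof strategy}
\label{sec:strategy}

Consider a packing as in Theorem~\ref{th:main}.
Rescale it so that the given radius is $1$, and discard the smaller spheres.
Let $V$ be the set of centers of the unit spheres.
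We call the larger spheres {\bf obstacles} and denote their union by $O$.
The objects $P_v$, $S_v$, $\theta_v$ and $s_v$ are defined from $V$ alone, so that $S_v$ may well overlap $O$.

The {\bf gap} between $v$ and an obstacle is the distance from $B(v,1)$ to this obstacle.
Let $N_v$ be the number of obstacles whose gap with $v$ is at most $1/2$.
The core of the paper is the following estimate.

\begin{proposition}
\label{prop:local}
Every $v\in V$ satisfies
\[
\vol(S_v\cap O)\ \leq\ a\,\theta_v+b\,s_v-\frac{N_v}{1000}.
\]
\end{proposition}

Let us deduce Theorem~\ref{th:main}.
Let $W$ be the volume of a fundamental domain, and let $E$ be the set of points outside $O$ at distance more than $\sqrt2$ from $V$.
Up to null sets, the complement of $O$ is partitioned by $E$ and the sets $S_v\setminus O$.
Propositions~\ref{prop:global} and~\ref{prop:local} give
\[
(1-\Phi)W\ \geq\ \vol(E)+\sum_v\left(4\sqrt2+\frac{N_v}{1000}\right).
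\]
A unit sphere has volume $4\sqrt2\,\Delta$, so this reads
\begin{equation}
\label{eq:main}
1-\Phi-\frac{\varphi}{\Delta}\ \geq\ \frac1W\left(\vol(E)+\sum_v\frac{N_v}{1000}\right).
\end{equation}
The right-hand side is non-negative, which proves Theorem~\ref{th:main}.

To prove Proposition~\ref{prop:local}, we make each obstacle pay for the part of $S_v$ that it covers.
It pays with the free directions that point towards it, and with the slack due to a unit sphere that could be put in its place.

\section{A tangent obstacle}
\label{sec:tangent}

The only properties of the Voronoi cell used in this section are that it is convex and that it contains both the unit sphere and the center of the tangent obstacle.
For later use, we allow the latter to have radius as small as $3/5$.

\begin{proposition}
\label{prop:tangent}
Let $e$ be a unit vector, $0<\kappa\leq5/8$ and $D=1/\kappa$.
Let $P$ be a closed convex set containing $B(0,1)$ and the point $z=De$.
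Set $S=P\cap B(0,\sqrt2)$ and $C=B(z,D-1)$.
Let $\theta$ be the solid angle of the set of unit vectors $u$ such that
\[
\sqrt2u\in P\quad\text{and}\quad \sqrt2\,\langle u,e\rangle>1+\frac\kappa2.
\]
Then $\vol(S\cap C)\leq a\,\theta+0.199$.
\end{proposition}

The last condition on $u$ means that $\sqrt2u$ is interior to $C$.

\subsection{Reduction to two variables}

Let $H$ be a half-plane bounded by the axis $\mathbb{R}e$.
For $A\subset H$, let $[A]$ be the volume swept by $A$ in a full turn around this axis.
Then $\vol(S\cap C)$ is the average over $H$ of $[S\cap C\cap H]$.
In the same way, $\theta$ is the average of the solid angles $\theta_H$ swept by the relevant directions of $H$.
It thus suffices to bound $[S\cap C\cap H]-a\theta_H$ for a fixed $H$.

Let $\Gamma$ be the arc $\partial B(0,\sqrt2)\cap C\cap H$, oriented away from its endpoint $\sqrt2e$, which is in $P$.
Let $x$ be the last point of $\Gamma$ which is in $P$.
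We consider three subsets of $H$:
\begin{itemize}
\item the triangle $T$ with vertices $0$, $z$ and $x$, whose angles at $0$ and $z$ we call $\psi$ and $\chi$;
\item the sector $Z$ of $B(0,\sqrt2)$ cut out by the angle of $T$ at $0$;
\item the sector $Y$ of $C$ cut out by the angle of $T$ at $z$.
\end{itemize}

\begin{lemma}
\label{lem:meridian}
One has $[S\cap C\cap H]-a\theta_H\leq F$, where
\[
F:=[Y]-[T]+4m_1(1-\cos\psi).
\]
Moreover, $d:=|z-x|$ satisfies $\sqrt{D^2-1}-1\leq d\leq D-1$.
\end{lemma}

\begin{proof}
Since $x\in\Gamma$, we have $\langle x,z\rangle\geq D+\frac12>2=|x|^2$.
Hence the segment $[x,z]$ meets $B(0,\sqrt2)$ only at $x$, and $Z=T\cap B(0,\sqrt2)$.
As $T\subset P$, this gives $\theta_H=2\pi(1-\cos\psi)$.

A point of $T\setminus Z$ lies, on its ray from $0$, between a point of $\Gamma$ and a point of $[x,z]$.
Both are in $C$, so $T\setminus Z\subset Y$.

Now let $p\in S\cap C\cap H$.
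The segment $[z,p]$ lies in $P\cap C\cap H$, and it meets $\Gamma$.
By the choice of $x$, it does so at a point of $Z$, hence of $T$.
Thus $p\in Y$.

The sets $S\cap C\cap H$ and $T\setminus Z$ are therefore disjoint subsets of $Y$, and
\[
[S\cap C\cap H]\leq[Y]-[T]+[Z].
\]
The first claim follows, because $[Z]-a\theta_H=(\frac{2\sqrt2}{3}-a)\theta_H=4m_1(1-\cos\psi)$.

We have $d\leq D-1$ because $x\in C$.
The segment of $H$ from $z$ which is tangent to the unit circle has length $\sqrt{D^2-1}>1$ and lies in $P$.
Its point at distance $1$ from the point of tangency has norm $\sqrt2$ and is at distance $\sqrt{D^2-1}-1$ from $z$, so it belongs to $\Gamma\cap P$.
The distance to $z$ increases along $\Gamma$, whence the lower bound on $d$.
\end{proof}

\subsection{Formulas}

Set $y:=D-d$ and $t:=y-1$, so that $C$ has radius $d+t$.
Lemma~\ref{lem:meridian} says that $0\leq t\leq D-\sqrt{D^2-1}$.
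With $D\geq8/5$, this gives
\begin{equation}
\label{eq:range}
0\leq t\leq0.352,\qquad d\geq0.6-t,\qquad \kappa\geq\frac{2t}{1+t^2}.
\end{equation}
The law of cosines in $T$, whose sides are $\sqrt2$, $d$ and $D$, yields
\[
1-\cos\chi=\frac{2-y^2}{2Dd},\qquad
1+\cos\chi=\frac{(2d+y)^2-2}{2Dd},
\]
\[
1-\cos\psi=\frac{(\sqrt2-y)(2D-\sqrt2-y)}{2\sqrt2\,D}.
\]
Since $[Y]=\frac{2\pi}3(d+t)^3(1-\cos\chi)$ and $[T]=\frac\pi3Dd^2\sin^2\chi$, we get
\begin{align*}
[Y]-[T]
&=\frac{2\pi}{3}\cdot\frac{2-y^2}{2D}\left(\frac{(d+t)^3}{d}-\frac{(2d+y)^2-2}{4}\right)\\
&=\frac{2\pi}{3}\cdot\frac{2-y^2}{2D}\left(D(2t-1)+\frac54-\frac{3t}2+\frac{3t^2}4+\frac{t^3}{d}\right).
\end{align*}
With $\mu:=3\sqrt2\,m_1/\pi=1.36678\ldots$, it follows that
\begin{equation}
\label{eq:F}
F=\frac{2\pi}{3}\,(\sqrt2-1-t)\,G,
\end{equation}
where
\[
G:=\mu-\frac{1+\sqrt2+t}{2}\,(1-2t+\kappa h),
\qquad
h:=\mu-\frac54+\frac{3t}2-\frac{3t^2}4-\frac{t^3}d.
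\]

\subsection{Checking the inequality}

Using \eqref{eq:range}, we bound $G$ by an affine function of $t$ on each of two intervals.

\paragraph{The case $0\leq t\leq0.15$.}
Here $d\geq0.45$, so $t^3/d\leq t^2/3$ and
\[
h\geq0.1167+1.5\,t-\tfrac{13}{12}t^2\geq0.1167+1.3375\,t.
\]
Since $\kappa\geq1.955\,t$, we get $\kappa h\geq0.228\,t+2.6\,t^2$, and then
\begin{align*}
G&\leq1.3668-(1.2071+0.5\,t)(1-1.772\,t+2.6\,t^2)\\
&\leq0.1597+1.639\,t-2.252\,t^2-1.3\,t^3.
\end{align*}
This polynomial is concave, so it lies below its tangent at $t=0.12$.
This gives
\[
G\leq0.197+1.043\,t.
\]

\paragraph{The case $0.15\leq t\leq0.352$.}
Here $d\geq0.248$, and
\[
h\geq0.1167+1.5\,t-0.75\,t^2-4.04\,t^3\geq0.31,
\qquad
\kappa\geq\frac{2t}{1+t^2}\geq0.05+1.62\,t.
\]
In both chains the middle term is concave, so the last inequality only has to be checked at the two endpoints.
Thus $\kappa h\geq0.0155+0.5\,t$, and
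\[
G\leq1.3668-(1.2071+0.5\,t)(1.0155-1.5\,t)\leq0.141+1.303\,t+0.75\,t^2.
\]
On this interval $t^2\leq0.502\,t-0.0528$, whence
\[
G\leq0.102+1.68\,t.
\]

\paragraph{Conclusion.}
If $G\leq p+qt$ with $q>0$, then
\[
(\sqrt2-1-t)\,G\leq(0.4143-t)(p+qt)\leq\frac{(p+0.4143\,q)^2}{4q}.
\]
The right-hand side is $0.09486\ldots$ in the first case and $0.09476\ldots$ in the second one.
By \eqref{eq:F}, $F\leq\frac{2\pi}{3}\times0.095<0.199$.
Averaging over $H$ proves Proposition~\ref{prop:tangent}.

\section{Away from tangency}
\label{sec:away}

We return to the setting of Section~\ref{sec:strategy} and take $v$ as the origin.
Let $C$ be an obstacle with center $De$, where $|e|=1$, and with gap $g$.
Its radius is $D-1-g\geq1$, so $D\geq2+g$.
For a unit vector $u$ and $\tau>0$, expanding $|\tau u-De|^2$ shows that
\begin{equation}
\label{eq:cap}
\tau u\in C\iff 1-\langle u,e\rangle\leq\frac{\tau-1-g}{2\tau}\left(2-\frac{\tau+1+g}{D}\right).
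\end{equation}

\subsection{Comparison with a tangent sphere}

The obstacle $C$ can overlap $S_v$ only if $g<\sqrt2-1$, which we assume in this subsection and in the next one.
Set
\[
\kappa:=\frac1D+\frac g2\ \leq\ \frac1{2+g}+\frac g2\ \leq\ \frac32(\sqrt2-1)<\frac58.
\]
We compare $C$ with the sphere $C':=B(e/\kappa,\,1/\kappa-1)$, which is tangent to $B(0,1)$.
Define the {\bf cap} of $C$ as the set of unit vectors
\[
K_C:=\left\{u\ :\ \sqrt2\,\langle u,e\rangle>1+\frac\kappa2\right\},
\]
and let $\theta_C$ be the solid angle of the free directions at $v$ which lie in $K_C$.

\begin{lemma}
\label{lem:gap}
One has $\vol(S_v\cap C)\leq a\,\theta_C+0.199\,\bigl(1-1.64(g+g^2)\bigr)$.
\end{lemma}

\begin{proof}
Every other point $w$ of $V$ satisfies $|w|\geq2$ and $|w-De|\geq D-g$, so that
\[
\langle w,e\rangle\leq\frac{|w|^2}{2D}+g\leq\frac{\kappa|w|^2}{2}.
\]
This means that $e/\kappa\in P_v$.
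Proposition~\ref{prop:tangent} thus gives
\begin{equation}
\label{eq:tangent}
\vol(S_v\cap C')\leq a\,\theta_C+0.199.
\end{equation}

We claim that if $\tau u\in C$ with $\tau\leq\sqrt2$, then $su\in C'$, where $s:=\tau-g\geq1$.
By \eqref{eq:cap} and its analogue for $C'$, it suffices to check that
\[
\tau\bigl(2-\kappa(s+1)\bigr)-s\left(2-\frac{\tau+1+g}{D}\right)
=g\left(2-\frac{\tau(s+1)}{2}+\frac{s-1}{D}\right)
\]
is non-negative.
It is, because $\tau(s+1)\leq2+\sqrt2$.

Now consider a ray from $0$ which enters $C$ at distance $\tau$ and leaves $S_v$ at distance $\rho>\tau$.
It enters $C'$ at a distance $\tau'$ with $1\leq\tau'\leq\tau-g$.
It leaves $C'$ beyond distance $\sqrt2$, because the product of its entry and exit distances is $2/\kappa-1>2$.
In polar coordinates, this ray thus contributes $(\rho^3-\tau'^3)/3$ to $\vol(S_v\cap C')$, and at most $(\rho^3-\tau^3)/3$ to $\vol(S_v\cap C)$.
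Furthermore,
\[
\frac{\rho^3-\tau^3}{\rho^3-\tau'^3}
=1-\frac{\tau^3-\tau'^3}{\rho^3-\tau'^3}
\leq1-\frac{(1+g)^3-1}{2\sqrt2-1}
\leq1-1.64(g+g^2).
\]
The last quantity lies in $[0,1]$.
We integrate over the rays and apply \eqref{eq:tangent}.
\end{proof}

\subsection{Disjoint caps}

The next lemma ensures that no free direction is used twice.

\begin{lemma}
\label{lem:disjoint}
The caps of distinct obstacles are disjoint.
\end{lemma}

\begin{proof}
As obstacles do not overlap, it suffices to show that $2u$ is interior to $C$ for every $u\in K_C$.
By \eqref{eq:cap}, this follows from
\[
\frac{1+\kappa/2}{\sqrt2}\geq\frac{1+g}{2}+\frac{3-2g-g^2}{4D},
\]
which can be rewritten
\[
D\left(2\sqrt2-2-\Bigl(2-\tfrac1{\sqrt2}\Bigr)g\right)\geq3-\sqrt2-2g-g^2.
\]
The coefficient of $D$ is positive for $g<\sqrt2-1$, so we may assume $D=2+g$.
The difference of the two sides is then
\[
(5\sqrt2-7)+g\left(3\sqrt2-4-\Bigl(1-\tfrac1{\sqrt2}\Bigr)g\right),
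\]
which is positive for $0\leq g<\sqrt2-1$.
\end{proof}

\subsection{Adding up the obstacles}

We can now prove Proposition~\ref{prop:local}.
An obstacle with center $De$ and gap $g$ contains the unit sphere centered at $(2+g)e$.
Add this sphere to $V$ for each of the $N_v$ obstacles with $g\leq1/2$.
The result is still a packing, so the third inequality of Proposition~\ref{prop:hales} gives
\[
s_v\geq\sum_{C\,:\,g\leq1/2}\left(1-\frac{g}{0.52}\right).
\]
Set $\theta_C=0$ when $g\geq\sqrt2-1$.
Lemma~\ref{lem:disjoint} gives $\sum_C\theta_C\leq\theta_v$.
It thus remains to check that each obstacle with $g\leq1/2$ satisfies
\[
a\,\theta_C+b\left(1-\frac g{0.52}\right)-\vol(S_v\cap C)\geq\frac1{1000}.
\]
If $g\geq\sqrt2-1$, the volume is zero and the left-hand side is at least $b/26>0.007$.
Otherwise, by Lemma~\ref{lem:gap}, it is at least
\[
0.2033-0.391\,g-0.199\bigl(1-1.64(g+g^2)\bigr)=0.0043-0.06464\,g+0.32636\,g^2.
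\]
The minimum of this quadratic polynomial is $0.00109\ldots$
This completes the proof of Proposition~\ref{prop:local}, and thus of Theorem~\ref{th:main}.

\section{Packings with $k$ sizes}
\label{sec:several}

Consider a periodic packing with radii $r_1>\dots>r_k$.
Set $\varepsilon_i:=r_{i+1}/r_i$ and $u_i:=1-\varphi_1-\dots-\varphi_i$, with $u_0=1$.
Theorem~\ref{th:main} says that $\varphi_i\leq\Delta u_{i-1}$, that is,
\begin{equation}
\label{eq:step}
u_i\geq(1-\Delta)\,u_{i-1}.
\end{equation}
Hence $u_k\geq(1-\Delta)^k$.
This proves the upper bounds in Corollaries~\ref{cor:k} and~\ref{cor:region}.

\subsection{Sharpness}

We make the usual construction \cite{Fur31,Laa16} quantitative.
Fill a cube of side $\ell\to\infty$, one size after the other, measuring densities relative to this cube.
A close packing gives $\varphi_1=\Delta-o(1)$.

Suppose that the first $i$ sizes have been placed.
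Increasing their radii by $r_{i+1}$ multiplies their volumes by at most $(1+\varepsilon_i)^3\leq1+7\varepsilon_i$.
The admissible centers for a sphere of radius $r_{i+1}$ thus occupy a fraction at least $u_i-7\varepsilon_i-o(1)$ of the cube.
Take a random translate of a close packing of such spheres, and keep those whose center is admissible.
By averaging, some translate achieves
\[
\varphi_{i+1}\geq\Delta(u_i-7\varepsilon_i)-o(1),
\quad\text{so that}\quad
u_{i+1}\leq(1-\Delta)u_i+7\varepsilon_i+o(1).
\]
Repeating the cube yields a periodic packing with $u_k\leq(1-\Delta)^k+7\sum\varepsilon_i+o(1)$.
This proves the right inequality of Theorem~\ref{th:rate} and, letting the $\varepsilon_i$ tend to $0$, the optimality in Corollary~\ref{cor:k}.

At each step we may also discard spheres, and so obtain any smaller density up to $o(1)$.
When the $\varepsilon_i$ tend to $0$, we approach in this way every point of the polytope of Corollary~\ref{cor:region}, which is thus proved.

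\subsection{The cost of a surface}

It remains to prove the left inequality of Theorem~\ref{th:rate}.

\begin{lemma}
\label{lem:surface}
For $1\leq i<k$, one has $\varphi_{i+1}\leq\Delta u_i-c_1\varepsilon_i\varphi_i$, with $c_1=5\cdot10^{-6}\Delta$.
\end{lemma}

\begin{proof}
Rescale so that $r_{i+1}=1$, and use the notation of Section~\ref{sec:strategy}.
Surround each obstacle of radius $r_i=1/\varepsilon_i$ by a shell of thickness $0.08$.
The volumes of these shells add up to at least $0.24\,\varepsilon_i\varphi_iW$.
Let $A$ be the set of points outside $O$ which lie in some shell.

A point lies in at most two shells.
Otherwise it would see two of the centers at an angle of at most $2\pi/3$, and their distance would be at most $1.08\sqrt3\,r_i<2r_i$.

At least half of each shell is outside $O$.
To see this, translate and rescale for a moment so that its obstacle is $B(0,1)$.
The other obstacles then have radius at least $1$, and the shell lies in $B(0,1.08)$.
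For $1\leq\tau\leq1.08$, compare the solid angles that another obstacle cuts out of $\partial B(0,\tau)$ and of $\partial B(0,\sqrt2)$.
By \eqref{eq:cap} and $2D-1-g\geq3$, the first one is at most the second one multiplied by
\[
\frac{0.08}{\sqrt2-1}\times\frac{2}{3-\sqrt2}\times\sqrt2<\frac12.
\]
The solid angles on $\partial B(0,\sqrt2)$ add up to at most $4\pi$, which proves the claim.

These two facts give $\vol(A)\geq0.06\,\varepsilon_i\varphi_iW$.
On the other hand, since $\sqrt2-1+0.08<1/2$, a point of $A$ lies either in $E$ or in a ball $B(v,\sqrt2)$ with $N_v\geq1$.
Such a ball has volume less than $12$, so $\vol(A)\leq\vol(E)+12\sum_vN_v$.
The right-hand side of \eqref{eq:main} is therefore at least $0.06\,\varepsilon_i\varphi_i/12000$, and the lemma follows.
\end{proof}

Since $\varphi_i=u_{i-1}-u_i$, Lemma~\ref{lem:surface} and \eqref{eq:step} give
\begin{align*}
u_{i+1}&\geq(1-\Delta-c_1\varepsilon_i)\,u_i+c_1\varepsilon_i\,u_{i-1}\\
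&\geq\bigl((1-\Delta)^2+\Delta c_1\varepsilon_i\bigr)u_{i-1}
\ \geq\ (1-\Delta)^2(1+c_1\varepsilon_i)\,u_{i-1}.
\end{align*}
Apply this either for all odd $i$ or for all even $i$, choosing the parity with the larger sum of the $\varepsilon_i$, and use \eqref{eq:step} for the remaining steps.
We get
\[
u_k\geq(1-\Delta)^k\left(1+\frac{c_1}{2}\sum_{i=1}^{k-1}\varepsilon_i\right).
\]
This proves Theorem~\ref{th:rate} with $c=c_1/2$, a constant that we have not tried to optimize.

\appendix

\section{Proof of Proposition~\ref{prop:partition}}
\label{sec:partition}

If a point $x$ is at distance less than $\sqrt2$ from two points $v$ and $w$ of $V$, then $\langle v-x,w-x\rangle<0$.
Recall that in a non-trivial linear relation between pairwise obtuse vectors, all the coefficients are non-zero and have the same sign.
This has three consequences:
\begin{itemize}
\item the points of $V$ at distance less than $\sqrt2$ from a given point are affinely independent, so there are at most four of them;
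\item the circumcenter $z_\sigma$ of a short set $\sigma$ lies in the relative interior of $\conv(\sigma)$;
\item no $w\in V\setminus\sigma$ is at distance less than $\sqrt2$ from $z_\sigma$, since $w-z_\sigma$ would have coefficient zero in the barycentric relation of $z_\sigma$.
\end{itemize}
Hence the proper faces of $P_v$ which meet the interior of $B(v,\sqrt2)$ correspond exactly to the short sets $\sigma$ containing $v$.
The face of $\sigma$ has dimension $4-|\sigma|$ and contains $z_\sigma$ in its relative interior.
Let $S_\sigma$ be its intersection with $B(v,\sqrt2)$.

Decompose $S_v$ into cones from $v$ over its boundary, then each $S_\sigma$ into cones from $z_\sigma$ over its relative boundary.
Writing $z_j$ for the circumcenter of the $j$-element set in a chain $\{v\}\subset\sigma_2\subset\sigma_3\subset\sigma_4$ of short sets (possibly stopped earlier), we obtain four kinds of pieces:
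\begin{itemize}
\item the $1$-cell of $v$;
\item the union of the triangles $\conv(v,z_2,\xi)$ over the apexes $\xi$ of $\sigma_2$;
\item the tetrahedra $\conv(v,z_2,z_3,\xi)$, where $\xi$ is an apex of $\sigma_3$;
\item the tetrahedra $\conv(v,z_2,z_3,z_4)$.
\end{itemize}
Since the circumcenters are interior, they subdivide each $\conv(\sigma)$ in the same way as barycenters would.
As $v$ varies, the pieces of the last three kinds thus assemble, in groups of $2$, $6$ and $24$, into the $2$-, $3$- and $4$-cells.
This proves the partition.
The angle sums follow because $v$ is interior to $S_v$ and, for a short pair $\sigma$, the midpoint $z_\sigma$ is relatively interior to $S_\sigma$.

\section{Proof of Lemma~\ref{lem:saturation}}
\label{sec:saturation}

Let $V$ be the packing, and take the midpoint of $\eta$ as the origin.
The apexes and the circumcenters of the short sets containing $\eta$ lie in the bisector plane of $\eta$, within distance $\sqrt2$ of its endpoints.
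They are thus in $B(0,1)$, and the cells with edge $\eta$ depend only on $V\cap B(0,1+\sqrt2)$.

Let $V_0$ be the set of points of $V$ with norm less than $\sqrt6$; note that $1+\sqrt2<\sqrt6$.
Add points of norm exactly $\sqrt6$ as long as this is possible while keeping a packing, and call the result $V_1$.
Then extend $V_1$ to a saturated packing $V_2$.
It suffices to show that $V_2\setminus V_1$ has no point of norm less than $\sqrt6$.

Suppose that $p$ is such a point.
The sum of its squared distances to the endpoints of $\eta$ is $2|p|^2+|\eta|^2/2\geq8$, so $|p|^2>2$.
Every $w\in V_1$ satisfies $\langle p,w\rangle\leq|p|^2$, since otherwise
\[
|p-w|^2<|w|^2-|p|^2<4.
\]
Thus $|\lambda p-w|$ is non-decreasing for $\lambda\geq1$, and the point $\sqrt6\,p/|p|$ is at distance at least $2$ from all the points of $V_1$.
This contradicts the choice of $V_1$.

\end{document}
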